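\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\En}{\mathsf E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title[Blowup for three-dimensional wave maps]{Finite-time blowup for three-dimensional wave maps into every negatively curved target and every non-flat surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
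\begin{document}
\begin{abstract}
We prove that wave maps on $\R^{1+d}$, $d\geq3$, can break down from smooth, compactly supported data as soon as the curvature of the target satisfies an algebraic nondegeneracy condition at a single point. The condition holds for every negatively curved manifold, for every non-flat surface, and for an open dense set of metrics on any manifold of dimension at least two. The target is only assumed to be smooth. On a backward light cone the singular solution has arbitrarily small range and is H\"older continuous up to the vertex. It is built from an infinite cascade of resonant four-wave interactions. The error of the resulting expansion is removed by high-frequency waves placed in the initial data.
\end{abstract}
\maketitle

\section{Introduction and main result}

A smooth map $U$ from Minkowski space $\R^{1+d}$ into a Riemannian manifold $(N,h)$ is a wave map if
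\begin{equation}\label{eq:wm}
 \cT(U):=D^\alpha\partial_\alpha U=-D_t\partial_tU+\sum_{j=1}^dD_j\partial_jU=0,
\end{equation}
with $D$ the induced covariant derivative. The conserved energy is critical for $d=2$ and supercritical for $d\geq3$; see \cite{Tataru}. A basic problem is to decide for which targets smooth solutions stay smooth.

For $d=2$ and closed targets, blowup requires a harmonic sphere \cite{ST}, so negative curvature prevents it. The converse is known in target dimensions two and three and for generic metrics \cite{Colbrook}. For $d\geq3$ there are self-similar singularities for spheres \cite{Shatah,DM}. Blowup for negatively curved targets was obtained by Cazenave, Shatah and Tahvildar-Zadeh \cite{CST} for $d=7$, by Donninger and Glogi\'c \cite{DG} for $d\geq8$, and by Wei \cite{Wei} for $d=6$. Each of these works designs a rotationally symmetric metric which carries a self-similar solution. The last of them leaves open both the dimensions $3\leq d\leq5$ and the hyperbolic target.

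We show that neither a special metric nor a high dimension is needed. Our sign convention is that $h(R(X,Y)Y,X)$ is the sectional curvature of an orthonormal pair. We say that the curvature is \emph{nondegenerate} at $p\in N$ if there are orthonormal $e,e'\in T_pN$ such that
\begin{equation}\label{eq:H}
 R(e,e')\text{ preserves }\operatorname{span}(e,e'),\qquad
 z\mapsto R(z,e)e\text{ is invertible on }e^\perp .
\end{equation}
Let $\mathcal C=\{(t,x)\in\R^{1+3}:-1\leq t<0,\ |x|\leq|t|\}$.

\begin{theorem}\label{thm:main}
Let $(N,h)$ be a smooth Riemannian manifold whose curvature is nondegenerate at $p$, and let $\mathcal U$ be a neighborhood of $p$. There is a wave map $U:\mathcal C\to\mathcal U$, smooth up to the base and the lateral boundary, which extends H\"older continuously to the vertex and satisfies
\begin{equation}\label{eq:rate}
 \limsup_{t\uparrow0}\ |t|\sup_{|x|\leq|t|}|\partial U(t,x)|_h=\infty .
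\end{equation}
Consequently, for every $d\geq3$ there are smooth data on $\R^d$, equal to $(p,0)$ outside a compact set and with initial position in $\mathcal U$, whose maximal forward smooth lifespan is finite.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\geq3$ and $\dim N\geq2$. Blowup from smooth compactly supported data occurs in each of the following cases.
\begin{enumerate}
\item At some point of $N$ all sectional curvatures are negative, or all are positive.
\item $N$ is a non-flat surface. Thus a complete surface is globally regular as a target if and only if it is flat.
\item $h$ belongs to a certain $C^2$-open and $C^\infty$-dense set of metrics on $N$.
\end{enumerate}
\end{corollary}

The solution consists of generations of wave packets of small amplitude. Within a generation many packets merge in pairs, doubling their frequency each time. The packets at the top of this binary tree then amplify negligible seeds into the packets of the next generation, which gain strength as they focus toward the vertex. Sections~\ref{sec:red}--\ref{sec:approx} turn this into a solution up to an error vanishing to infinite order. The expansion has instabilities that are too strong for a direct perturbation argument. In Section~\ref{sec:exact} we stabilize it by a force, and we produce that force by the interaction of further waves.

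Several ideas come from elsewhere. We use resonant geometric optics \cite{JMR} and, as in \cite{CKSTT}, a designed set of resonant quartets. The scheme of a mechanism that builds a smaller copy of itself is Tao's \cite{Tao}. Amplification of negligible seeds drives the layered constructions for the Euler equations in \cite{CMZ} and in the work of OpenAI presented in \cite{Zheng}; parametric resonance for wave maps appears in \cite{NY}. The last step is inspired by convex integration \cite{DS} and by Coron's return method \cite{Coron}. No result of these papers is used in the proof.

\section{Focusing coordinates and resonant reduction}\label{sec:red}

\subsection{Expansion of the equation}

We use normal coordinates centered at $p$. For a vector field $W$ along a map $u$, put $\cF_u(W)=(d\exp_u)_W^{-1}\cT(\exp_uW)$. By the chain rule,
\begin{equation}\label{eq:F}
\begin{split}
 \cF_u(W)={}&D^\alpha D_\alpha W+\Phi_0(W)\cT(u)+\Phi_1(W)(\partial^\alpha u,\partial_\alpha u)\\
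 &+\Phi_2(W)(\partial^\alpha u,D_\alpha W)+\Phi_3(W)(D^\alpha W,D_\alpha W).
\end{split}
\end{equation}
The $\Phi_i$ are smooth tensors defined near the zero section of $TN$. We have $\Phi_0=1+O(|W|^2)$ and $\Phi_1,\Phi_2=O(|W|)$. The tensor $\Phi_3$ is the Christoffel symbol of normal coordinates, so $\Phi_3(W)(X,X)=\frac23R(W,X)X+O(|W|^2|X|^2)$.

Let three waves $B_je^{i\ip{k_j}{z}}$ satisfy $\ip{k_1}{k_2}+\ip{k_1}{k_3}+\ip{k_2}{k_3}=0$. Summing over permutations and using the Bianchi identity, their trilinear contribution to $\frac23R(W,\partial^\alpha W)\partial_\alpha W$ has coefficient
\begin{equation}\label{eq:tri}
 -2\bigl[\ip{k_1}{k_2}R(B_3,B_1)B_2+\ip{k_1}{k_3}R(B_2,B_1)B_3\bigr].
\end{equation}
Define
\[
 M_\vartheta(X,Y)z=(1-\vartheta)R(z,X)Y+\vartheta R(z,Y)X,\qquad M_\vartheta(X,Y)^T=M_\vartheta(Y,X).
\]
By \eqref{eq:H}, $R(e',e)e=Ke'$ and $R(e,e')e'=Ke$ with $K\neq0$. Fix $e_*=e+\alpha e'$ with $\alpha\neq0$ small. The operator $M_{1/2}(e,e_*)$ preserves $\operatorname{span}(e,e')$, where its determinant is $-\alpha^2K^2/4$. On the orthogonal complement it is close to $R(\cdot,e)e$. Hence
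\begin{equation}\label{eq:M}
 M_\vartheta(e,e_*)\text{ is invertible for $\vartheta$ near }1/2 .
\end{equation}

\subsection{Scales and conventions}\label{sec:scales}

Generation $n$ has a length $L=L_n$, an accuracy parameter $\kappa=\kappa_n$ and an exponent $\epsilon=\epsilon_n$. A subscript $+$ refers to generation $n+1$. We set
\[
 \lambda=L^{-\epsilon},\qquad L_+=L/\lambda,\qquad \theta=\lambda^{-1/10},\qquad
 \ell=\frac{L_+\theta_+^2}{L\theta^2},
\]
and require
\[
 0\leq\kappa_+^2-\kappa^2\leq10^{-2},\qquad \epsilon\kappa^2\leq10^{-2},\qquad
 \epsilon(1-\epsilon/2)\leq\epsilon_+\leq\epsilon .
\]
Then $\lambda^{1+\epsilon/3}\leq\lambda_+\leq\lambda^{1+\epsilon}$. Every argument below works if $\kappa$ is large, $\epsilon$ is small in terms of $\kappa$, and $L$ is small in terms of both, locally uniformly in $(\kappa,\epsilon)$. Sequences with these properties and with $\kappa_n\to\infty$ exist: keep $\kappa$ and $\epsilon$ fixed until $L$ is small enough for the next step of $\epsilon$, and keep $\kappa$ fixed until $\epsilon$ is small enough for the next step of $\kappa$.

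Section~\ref{sec:freq} fixes numbers $\delta$ and $\Lambda$ with
\[
 \delta\sim\lambda^{-1/1000},\qquad \Lambda\sim L^{-1/500},\qquad a:=\Lambda^{-1/2}.
\]
Here $\sim$ allows constant factors. The signs $\approx$ and $\lessapprox$ allow factors $\lambda^{O(\epsilon)}$; thus $\ell\approx\lambda^{-1}$. In a factor $\lambda^C$ the exponent may depend on $\kappa$, but never on $\epsilon$ or on the number of derivatives being estimated. Therefore $\lambda^C\leq a^{-1/100}$. An error is \emph{negligible} if it can be made smaller than any prescribed power of $L$, with any prescribed number of derivatives. The prescriptions will depend only on $\kappa$.

\subsection{Coordinates}

Let $s=t-x_1$, $v=t+x_1$, $y=(x_2,x_3)$. For $s<0$, generation $n$ uses the rescaled Rosen coordinates $z=(\tau,V,Y)$,
\[
 \tau=-\frac Ls,\qquad V=\frac{v-|y|^2/s}{L\theta^2},\qquad Y=-\frac y{\theta s}.
\]
The Minkowski metric is $L^2\theta^2\tau^{-2}(-\dd\tau\,\dd V+|\dd Y|^2)$, the cone is $\{V\leq0\}$, and
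\[
 L^2\theta^2\tau^{-2}\,\Box W=\tau(-4\partial_\tau\partial_V+\Delta_Y)(W/\tau).
\]
The next generation has $\tau=\lambda\tau_+$ and $V=\ell V_+$. In Sections~\ref{sec:red}--\ref{sec:approx}, $\ip\cdot\cdot$ denotes the form $-\dd\tau\,\dd V+|\dd Y|^2$.

The fields $\partial_V,\partial_Y$ are Killing fields of Minkowski space, and $V\partial_V-\tau\partial_\tau$ is the scaling field. Put
\[
 Z=\bigl(\lambda^{-5}(V\partial_V-\tau\partial_\tau),\ \ell^2\delta\,\partial_V,\ \partial_Y\bigr).
\]
We write $F=\cO(\sigma)$ if $|Z^\alpha F|\leq C_\alpha\lambda^C\sigma$ for all $\alpha$. Each field of $Z_+$ is the corresponding field of $Z$ times a constant at most $\lambda^{-\epsilon/30}$. Equations are imposed only on $V\leq0$. When necessary we extend functions to $V\leq\ell^2\delta$ by Seeley's extension operator, which preserves these bounds.

\subsection{The envelope system}

A \emph{frequency} is a null vector $\xi=\omega(1,\beta,b)$ with $\omega>0$, $b\in\R^2$ and $\beta=|b|^2$. We have
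\[
 \ip\xi{\xi'}=-\tfrac12\omega\omega'|b-b'|^2,\qquad X_\xi:=\partial_\tau+\beta\partial_V+b\cdot\partial_Y .
\]
Consider
\begin{equation}\label{eq:lead}
 W=2a\tau\Re\sum_\xi\varsigma_\xi\,\omega_\xi^{-1/2}A_\xi(z)\,e^{i\Lambda\ip\xi z},\qquad|\varsigma_\xi|=1 .
\end{equation}
The same wave, written in the coordinates of two consecutive generations, satisfies
\begin{equation}\label{eq:gain}
 |A|^2=(\ell\lambda^2)^{-1}|A_+|^2\approx\lambda^{-1}|A_+|^2 .
\end{equation}
This is the gain from focusing.

A \emph{quartet} is a relation $\xi_1+\xi_2=\xi_3+\xi_4$. Each quartet used below introduces a new frequency, so we can choose the phases with $\varsigma_1\varsigma_2\bar\varsigma_3\bar\varsigma_4=\pm i$. By \eqref{eq:tri}, a quartet contributes the following terms to the equations at order $a\Lambda$:
\begin{equation}\label{eq:env}
\begin{aligned}
 X_1A_1&=-g\tau^2M_\vartheta(A_3,A_4)\bar A_2,&\quad X_3A_3&=g\tau^2M_\vartheta(A_1,A_2)\bar A_4,\\
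 X_2A_2&=-g\tau^2M_\vartheta(A_4,A_3)\bar A_1,&X_4A_4&=g\tau^2M_\vartheta(A_2,A_1)\bar A_3 .
\end{aligned}
\end{equation}
Here $\vartheta=\ip{\xi_1}{\xi_4}/\ip{\xi_1}{\xi_2}$, and $g$ is real with $|g|=|\ip{\xi_1}{\xi_2}|(\omega_1\omega_2\omega_3\omega_4)^{-1/2}$. We write $\mathcal E(A)=0$ for the system obtained by summing over the quartets. The trivial resonances $\xi+\eta-\eta=\xi$ add to $X_\xi A_\xi$ the terms
\begin{equation}\label{eq:xpm}
 -i\tau^2(\omega_\xi\omega_\eta)^{-1}\ip\xi\eta R(\bar A_\eta,A_\eta)A_\xi .
\end{equation}
They vanish for real amplitudes. Their linearization at real amplitudes is real and depends only on the imaginary part of the perturbation.

\section{The frequencies and their resonances}\label{sec:freq}

\subsection{Two binary trees}

For a timelike vector $Q=\Omega(1,|\bar b|^2+\sigma^2,\bar b)$ let $\En_Q=2\ip\cdot Q/\ip QQ$. For a frequency $\xi$,
\begin{equation}\label{eq:sphere}
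 \En_Q(\xi)=\frac\omega\Omega\Bigl(1+\frac{|b-\bar b|^2}{\sigma^2}\Bigr),\qquad
 \ip{j\xi+xQ}{j\xi+xQ}=x\bigl(x+j\En_Q(\xi)\bigr)\ip QQ .
\end{equation}
In particular $Q-\xi$ is null exactly on the two-sphere $\En_Q(\xi)=1$.

Generation $n$ receives from its predecessor the numbers $\delta,\Lambda$ and a vector $P=(1,2r^2,(r,0))$ with $\lambda^{2/5}\leq r\leq\lambda^{1/2}$. For $n=0$ we choose them freely. We call $\En=\En_P$ the \emph{energy}; it equals $2\omega(1+O(1/r))$ for bounded $b$. Put
\[
 E_j=\delta+2^j(1-\delta),\qquad\tau_*=\delta^{-21},\qquad\tilde r^2=8\cdot2^{-J}/\tau_*,\qquad
 P_+=\Omega(1,2\tilde r^2,(\tilde r,0)).
\]
Here $\Omega$ is determined by $\En(P_+)=E_J+1$, and the integer $J$ is chosen so that $\Lambda_+:=\Lambda\Omega\ell\sim L_+^{-1/500}$. Thus
\[
 2^J\approx\lambda\delta^{-2}.
\]
In the next coordinates $P_+$ has the form required of $P$, with $r_+^2\approx\lambda\delta^{23}$. Choose $J'$ so that $\delta_+:=(E_{J'}+\delta)/(E_J+1)\sim\lambda_+^{-1/1000}$.

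Split $P_+=\rho+c$ and $\delta_+P_+=\rho'+c'$ into frequencies, with $\En(c)=1$ and $\En(c')=\delta$. Each of $c,c'$ ranges over a circle, and we choose it at random. We call $\rho,\rho'$ the \emph{roots} and $c,c'$ the \emph{triggers}. By \eqref{eq:sphere}, up to factors $1+o(1)$,
\[
 \beta_\rho=\beta_{\rho'}=\tilde r^2,\qquad\beta_c=8/\tau_*,\qquad\beta_{c'}=8\delta_+/(\delta\tau_*).
\]

The roots have energies $E_J$ and $E_{J'}$. We decompose them recursively, calling a frequency of energy $E_j$ a \emph{node of level} $j$. Given a node $\xi_3$ of level $j+1$, choose a \emph{catalyst} $\xi_4$ of level $j$, with energy $\delta$ and with $b_4$ uniformly distributed in $1\leq|b_4|\leq2$. Since $E_{j+1}+\delta=2E_j$, there is a circle of splittings
\[
 \xi_3+\xi_4=\xi_1+\xi_2,\qquad\En(\xi_1)=\En(\xi_2)=E_j .
\]
By \eqref{eq:sphere}, $b_1$ and $b_2$ are nearly antipodal on a circle of radius $\sim(\delta2^{-j})^{1/2}$ whose center is $b_3+O(\delta2^{-j})$. Choose the splitting at random among those for which $|b_1|$ and $|b_2|$ are at least half this radius. Summing a geometric series gives, for all nodes of level $j$ other than the roots,
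\begin{equation}\label{eq:beta}
 \beta\sim\delta2^{-j},\qquad g^2\sim\delta2^{-j}.
\end{equation}
We call $\xi_1,\xi_2$ the parents and $\xi_3$ the child. Nodes of level zero are \emph{leaves}. Leaves, catalysts and triggers are the \emph{supply} frequencies, which the previous generation must produce. They have energy $1$ or $\delta$.

For a frequency $\xi$ of generation $n+1$ put $\xi^*=\En_{P_+}(\xi)P_+-\xi$, which is null. Seen from generation $n$, a supply frequency $\zeta$ of generation $n+1$ is called a \emph{signal}, and $\zeta^*$ is its \emph{idler}. The two form a quartet with $(\rho,c)$ or $(\rho',c')$. Since $r_+$ is large,
\begin{equation}\label{eq:idler}
 \beta_\zeta\lessapprox\ell^2,\qquad\beta_{\zeta^*}=4\tilde r^2(1+O(1/r_+)),\qquad
 \vartheta=\tfrac12+o(1),\qquad|g|\approx2^{-J/2}/\tau_* .
\end{equation}

\subsection{Absence of accidental resonances}

A \emph{word} is a sum of frequencies with signs, and its length is the number of terms. An identity between words is \emph{formal} if it follows from the quartets of the trees. Note that the supply frequencies are formally independent. We write $\omega(k)$ for the first component of $k$.

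\begin{lemma}\label{lem:generic}
Given $S=S(\kappa)$, the choices can be made so that the following hold.
\begin{enumerate}
\item No interval of length $\lambda^{-1/2}$ contains the numbers $\beta$ of more than $\lambda\delta^{45}$ leaves and catalysts.
\item Let $k$ be a word of length at most $S$ in the frequencies of generation $n$, the signals and the idlers. Either $k=0$ formally, or $|\omega(k)|\geq\lambda^{-C}$. Either $k$ is formally an integer multiple of some $\xi$ or $\xi^*$, or $|\ip kk|\geq\lambda^{-C}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reveal the choices one at a time, from the roots down. We show that both statements hold with probability $1-o(1)$.

(1) Conditionally on earlier choices, the number $\beta$ of a catalyst lies in a given interval of length $2\lambda^{-1/2}$ with probability $O(\lambda^{-1/2})$. For a leaf, the center of the circle has modulus at least $\lambda^{-1/10}$ except with probability $O(\lambda^{-1/5}\delta^{-2})$, and then the probability is at most $\lambda^{-1/6}$. The expected number of pairs at distance at most $\lambda^{-1/2}$ is therefore $\lesssim4^J\lambda^{-1/10}\approx\lambda^2\delta^{96}$. Apply Markov's inequality.

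(2) There are $\lambda^C$ words. Call a word \emph{central} if it is formally $xP_+$ with $x\in\Z+\delta_+\Z$. As the coefficients are bounded, such an $x$ is zero or at least $\delta_+$ in modulus. For any other word consider the last choice on which it formally depends. Then $k=k'+j_1\xi_1+j_2\xi_2$ with $(j_1,j_2)\neq0$, or $k=k'+jc$ with $j\neq0$ and $c$ a trigger. The word $k'$ has bounded length and is determined by earlier choices. In the rest of the proof $P$ denotes the vector received by the generation of this last choice, and $\hat P$ the vector that it passes on.

In the first case write $\xi_{1,2}=\frac12(\xi_3+\xi_4)\pm w$. In the rest frame of $P$, the catalyst has density at most $\lambda^C$ on a round sphere. The vector $w$ has density at most $\lambda^C$ on a circle orthogonal to $P$ and $\xi_3+\xi_4$. Suppose that $n_1$ or $n_2$ is at distance at least $\lambda^{-C}$ from $\R P$. The elementary sublevel bounds for affine functions on a sphere and on a circle then show that, for any constant $A$,
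\begin{equation}\label{eq:sub}
 |A+\ip{n_1}{\xi_4}+\ip{n_2}w|\leq\sigma\quad\text{has probability at most }\lambda^{C'}\sigma^{1/8}.
\end{equation}
The same holds for $A+\ip{n_1}c$ if $n_1$ is at distance at least $\lambda^{-C}$ from $\operatorname{span}(P,\hat P)$.

Apply this first to $\omega(k)$ and to the $Y_2$-component of $k$. Both are at least $\lambda^{-C}$ in modulus for all noncentral words of bounded length. The vectors $P$ and $\hat P$ have no $Y_2$-component, so noncentral words stay away from their span. Next, in the first case,
\[
 \ip kk=A+\ip{(j_1+j_2)k'+2j_1j_2\xi_3}{\xi_4}+2(j_1-j_2)\ip{k'}w .
\]
So \eqref{eq:sub} applies unless both coefficient words are formal multiples of $P$. If $j_1=j_2$ this forces $k\in j_1\xi_4+\R P$. Otherwise it forces $k'\in\R P$ and $j_1j_2=0$. In the second case the bound applies unless $k'$ is central. Thus every exceptional word is a multiple of a frequency of generation $n$, or equals $j\xi+xP_+$ with $\xi$ a trigger or a frequency of generation $n+1$. For these words, and for central ones, \eqref{eq:sphere} gives the claim.
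\end{proof}

\subsection{Splitting the triggers}\label{sec:split}

Signals produced by the same trigger must not overlap, since they would form further quartets with each other. We therefore replace each of $c,c'$ by a train of $I=\lceil\lambda\delta^{40}\rceil$ slightly different triggers. Number them $c_1,\dots,c_{2I}$, alternating between the trains, and put
\[
 T=\tau_*\ell\delta^{-18},\qquad\tau_i=\tau_*+iT/\delta .
\]
The trigger $c_i$ will cross $V=0$ at time $\tau_i$. Let $P_i$ be the sum of $c_i$ and its root. We assign each signal to a trigger in the train that matches its energy. The triggers of the next generation are assigned to $c_{2I-1}$ and $c_{2I}$. The leaves, and likewise the catalysts, are ordered by $\beta$ and assigned cyclically to the other triggers. By Lemma~\ref{lem:generic}(1), those assigned to one trigger have $\lambda_+^{-1/2}$-separated values of $\beta$ in their own coordinates. We need
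\begin{equation}\label{eq:exactres}
 \En_{P_i}(\zeta)=1\quad\text{whenever $\zeta$ is assigned to }c_i ,
\end{equation}
and from now on $\zeta^*=P_i-\zeta$.

This is achieved by a perturbation of size $\lambda^C\iota$, where $\iota=\lambda^{-C_1}$ is so small that Lemma~\ref{lem:generic} survives in both generations concerned. Keep the random directions fixed and let the energies of the supply frequencies vary. The quartets determine the energies of all nodes, and hence $\Omega$, $\delta_+$ and the whole configuration. Each splitting has bounded derivative in the variables $(\log\omega,b)$, so the dependence has Lipschitz constant $\lambda^C$. Condition \eqref{eq:exactres} prescribes each supply energy as its unperturbed value plus a continuous function of size $\lambda^C\iota$. Brouwer's theorem gives a solution. Finally let $c_i$ be the point with $b_{c_i}=b_c+i\iota\mathbf e$ on the sphere \eqref{eq:exactres} containing $c$, and similarly for $c'$. The unit vector $\mathbf e$ is chosen with components at least $1/10$ in modulus along $b_c$ and along $(1,0)$.

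The following words are then nonresonant, in the sense that $|\ip kk|\geq\lambda^{-C}$:
\begin{enumerate}
\item[(N1)] $k=P_i-\eta$, with $\eta$ a signal or idler of another trigger in the same train;
\item[(N2)] $k=\zeta+\eta^*-\rho$, with $\zeta\neq\eta$ two triggers of one train of the next generation, and $\rho$ the root that produces them.
\end{enumerate}
Indeed $k=\xi+\Delta$, where $\xi$ is null and $\Delta$ is a difference of two triggers of one train. It suffices to bound below the logarithmic derivative of $\omega_c|b_c-b_\xi|^2$ in the direction $\mathbf e$, in the coordinates of that train. In (N1), $|b_\xi|\ll|b_c|$ and the second factor contributes $\gtrsim1/|b_c|$, which dominates. In (N2), $|b_\xi|\gg r$ and the first factor contributes $\gtrsim1/r$, which dominates.

\subsection{Supports}\label{sec:tubes}

Every amplitude will be supported in a \emph{tube} in $\{V\leq0,\ \frac14\leq\tau\leq\frac34\lambda\}$. Tubes depend on a constant $w$, independent of $\lambda$, which may be increased finitely many times. Put $\ell_*=\ell\delta^{-17}$, let $\beta_*\sim\delta2^{-J}$ be a lower bound for the speeds in \eqref{eq:beta}, and set
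\[
 \mathcal D(\beta)=\{\tau\geq1-w\ell_*,\ V\geq\beta(\tau-1)-w\ell_*\},\qquad
 \mathcal Z_i=\{|\tau-\tau_i|\leq wT,\ V\geq-w\ell_*\}.
\]
\begin{center}
\begin{tabular}{@{}ll@{}}
\toprule
Frequency&Tube\\
\midrule
leaf or catalyst&$\{|V-\beta(\tau-1)|\leq w\ell_*\}\cup\mathcal D(\beta_*)$\\
root&$\mathcal D(\beta)$\\
other node&$\mathcal D(\beta_*)$\\
trigger $c_i$&$\{|V-\beta(\tau-\tau_i)|\leq w\ell_*\}\cup\mathcal Z_i$\\
signal or idler of $c_i$&$\{|V-V_\zeta-\beta(\tau-\tau_\zeta)|\leq w\tilde r^2T,\ \Theta_i\leq w\log^2\lambda\}$\\
\bottomrule
\end{tabular}
\end{center}
Here $(\tau_\zeta,V_\zeta)$ is the point where the central lines of the packets $\zeta$ and $c_i$ cross. The function $\Theta_i$, defined in \eqref{eq:q}, falls from $\log^3\lambda$ to $0$ across the packet $c_i$. In the transverse variable we require $\theta|Y|\leq1/2$, and signals and idlers are confined further in Section~\ref{sec:models}. Transport along a tube changes $\theta Y$ by less than $\lambda^{-1/15}$, so these restrictions will be preserved.

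The following facts are immediate from the parameters. The set $\mathcal D(\beta_*)$ leaves the cone at $\tau\approx\delta^{-20}\ll\tau_*$. Roots and idlers leave it at $\tau\lessapprox\delta^{-40}\ll\lambda$. In the coordinate $V_+$, tubes of signals and idlers have width $\approx\ell\delta^{-16}$, and those of signals with the same trigger are $\gtrapprox\ell\delta^{-19}$ apart. Near $\tau_*$ the signals form four groups, mutually $\gtrsim\delta$ apart. Leaves lie at $V_+\sim-\delta$, catalysts near $[-4,-1]$, and the two trains near $-8\delta_{++}/\delta_+$ and $-8$. Relative to the signals, idlers move by $\approx\ell\delta^{-17}$ between consecutive $\tau_i$, and by $\approx\delta^{21}$ in total during the trains. By \eqref{eq:idler}, idlers of different groups never meet.

\begin{lemma}\label{lem:select}
Let $k\neq0$ be a word of bounded length in frequencies whose tubes contain a point $z$. Then $|\omega(k)|\geq\lambda^{-C}$. Either $|\ip kk|\geq\lambda^{-C}$, or $k=j\xi$ for a frequency $\xi$ whose tube, with a larger $w$, contains $z$. Every relation of bounded length among at most four such frequencies is a multiple of a quartet of a tree or of a quartet $\zeta+\zeta^*=P_i$.
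\end{lemma}
\begin{proof}
At most one trigger of each train is present at $z$, and likewise for the signals and idlers of the next trains. So we can apply Lemma~\ref{lem:generic} to the unperturbed word.

Let $\tau<\tau_*/2$. Inside an enlarged $\mathcal D(\beta_*)$ all nodes and catalysts are allowed. Outside it the frequencies present, apart from triggers, are only leaves, only catalysts, or only roots. These generate no other frequency. Triggers are formally independent of everything else.

Let $\tau\geq\tau_*/2$, and suppose first that no two frequencies at $z$ have a central unperturbed sum. Then a word can be a multiple of a root, trigger, signal or idler only if that frequency is present. For a node $\xi$ of positive level in the next generation, a multiple of $\xi$ requires all its leaves and catalysts to be present as signals. A multiple of $\xi^*$ requires all of them as idlers. Indeed the leaves enter $\xi$ with one sign and the catalysts with the other, and $1,\delta_+$ satisfy no bounded integer relation. Both cases are excluded by the separation of the groups.

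A central sum occurs in two situations. In an enlarged $\mathcal Z_i$ the only central sum available is $P_i$, at most one signal of $c_i$ is involved, and only one group is present. The additional null words of the unperturbed configuration are multiples of (N1). After $\tau_{2I}$, the idler of one trigger of the next generation may cross the signal of another in the same train. Only the roots are present with them, and the additional words are multiples of (N2).

Finally, a relation combining two or more quartets of a tree involves at least five frequencies: two catalysts, two lowest parents and a highest child.
\end{proof}

\section{The envelope cascade}\label{sec:env}

\subsection{The model packets}\label{sec:models}

Each supply frequency carries a real \emph{model} amplitude with $X_\xi A_\xi=0$. Put $d_n=\lambda_n^{-1/20}$ and $\varrho_n=\frac14+\sum_{j\geq n}d_j$. Fix a bump function $\psi\geq0$ supported in $[-1,1]$, and a large constant $\Theta$.

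Polarize the roots along $e$, and alternate $e$ and $e'$ down the levels. A catalyst has the polarization of the child in its quartet. At $\tau=1$ every leaf has the scalar amplitude $\mathsf h\varphi(V,Y)$, where $\mathsf h^2=\delta^{12}/\ell$. The cutoff $0\leq\varphi\leq1$ equals one for $|V|\leq10\ell$, $\theta|Y|\leq\varrho_++d_n/4$, and is supported in $|V|\leq11\ell$, $\theta|Y|\leq\varrho_++d_n/2$.

Catalysts and triggers contain a transverse cutoff, transported along their rays. At $\tau=1$ it equals one for $\theta|Y|\leq\varrho_++3d_n/4$ and vanishes for $\theta|Y|\geq\varrho$. Signals and idlers are confined to $\theta|Y|\leq\varrho_++d_n/8$. Put
\[
 \mathsf h_j=\mathsf h\tanh^j\Theta,\qquad\ell_j=\ell\min(2^{j/2},\delta^{-15}),\qquad t_j=1+100\sum_{i\leq j}\ell_i .
\]
A catalyst of level $j$ has a scalar amplitude $h_4^0$ proportional to $\psi((V-\beta(\tau-t_j))/\ell_j)$, normalized by $\int gKh_4^0\,\dd\tau=\Theta/\mathsf h_j$. We take $\Theta$ so large that $\mathsf h_J\geq\delta^{1/100}\mathsf h$.

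Let $\mathsf r$ be $\mathsf h_J$ or $\mathsf h_{J'}$, according to the root. The trigger $c_i$ has amplitude $\mathsf c\,\psi_i\,e_*$, with $\psi_i=\psi((V-\beta(\tau-\tau_i))/\ell)$. The couplings $|g|$ of its quartets agree up to $1+o(1)$. Using any one of them, we define $\mathsf c$ and $\Theta_i$ by
\begin{equation}\label{eq:q}
 q_i=|g|\tau_*^2\mathsf r\mathsf c\,\psi_i,\qquad\int_\R q_i\,\dd\tau=\log^3\lambda,\qquad\Theta_i=\int_\tau^\infty q_i\,\dd\tau' .
\end{equation}
Thus $\mathsf c^2\approx\lambda^3\delta^{82}/\mathsf r^2$.

Let $\mathsf s_\zeta$ be the size of the model of a signal, in the coordinates of generation $n$. By \eqref{eq:gain} and \eqref{eq:beta}, $\mathsf s_\zeta^2\leq\delta^{-14}$ for leaves and for catalysts with $2^{j/2}\leq\delta_+^{-15}$. For the other catalysts $\mathsf s_\zeta^2\leq2^j\delta^{16.9}$, and there are $\lessapprox2^{J-j}$ of level $j$. For triggers $\mathsf s_\zeta^2\leq\lambda\delta^{69}$. Consequently
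\begin{equation}\label{eq:budget}
 \sum\mathsf s_\zeta^2\leq\lambda\delta^{14.5}\leq\delta^2\mathsf r^2
\end{equation}
for every sum containing at most one signal of each trigger. This inequality says that the roots can afford the next generation.

\subsection{Solution of the envelope system}

\begin{proposition}\label{prop:env}
Let $k$ be any integer. There are real amplitudes $A^0=\cO(1)$, supported in the tubes, with $\mathcal E(A^0)=\cO(\lambda^{-k})$. They reduce to the models of generation $n$ for $\tau\leq3/4$, and to those of generation $n+1$ for $\tau\geq\lambda/4$.

Let $F=\cO(\sigma)$ be supported in the tubes and in $1/2\leq\tau\leq3\lambda/4$. Then there is $B=\cO(\sigma)$, supported in the same way, with $\mathcal E'(A^0)B=F+\cO(\lambda^{-k}\sigma)$. The map $F\mapsto B$ is real linear and acts separately on real and imaginary parts. For $\tau\geq\lambda/4$, $B$ is the backward integral of $F$ along the rays.
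\end{proposition}
\begin{proof}
We estimate only derivatives in $V$ and $Y$. Derivatives in $\tau$ follow from the equations, each $\tau\partial_\tau$ costing less than $\lambda^4$.

\emph{Step 1: an ordinary differential equation for the trees.} For our polarizations \eqref{eq:env} is the scalar system
\[
 X_1h_1=-gK\tau^2h_2h_3h_4,\qquad X_3h_3=gK\tau^2h_1h_2h_4,
\]
with the symmetric equations for $h_2,h_4$. Cut off its right-hand sides for $V\geq15\ell$. First replace the fields $X_\xi$ of the nodes by $\partial_\tau$, the factor $\tau^2$ by one, and the catalysts by their models. The levels then act in disjoint time intervals. Two parents of size $\mathsf h_j\phi$ produce a child of size $\mathsf h_{j+1}G(\phi)$, where
\[
 G(\phi)=\phi\tanh(\Theta\phi)/\tanh\Theta,\qquad G(1)=1 .
\]
By symmetry, the normalized variation of the child is $G'(\phi)$ times the average of those of the parents. Given $\gamma>0$, there are $x_0,x_1$ such that, for large $\Theta$, $G'\leq1+\gamma$ on $[0,1]$ unless $x_0\leq\Theta\phi\leq x_1$. In that range $G(\phi)/\phi$ is bounded away from one, so an orbit stays there for a bounded number of steps. The linearized system therefore has a solution operator $L^1_\tau\to L^\infty_\tau$ of norm at most $CJ(1+\gamma)^J\leq\delta^{-1/100}$, if $\gamma$ is small. Here we take the maximum over nodes. The quadratic remainders are bounded level by level. Hence forces of size at most $\delta^{1/4}\mathsf h$ perturb the solution with Lipschitz constant $O(\delta^{-1/100})$. Differentiating gives the same estimate with any number of derivatives $\ell\delta^{1/2}\partial_V$ and $\partial_Y$, since each of these gains $\delta^{1/2}$ on the data and the coefficients.

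\emph{Step 2: the trees.} Write the amplitude of each node in the coordinates that are constant along its rays and equal $(V,Y)$ at $\tau=1$. While the catalysts of level $j$ pass, the coordinates of the nodes concerned differ from $(V,Y)$ by $O(\delta\ell)$ and $O(\delta)$. These shifts and the factor $\tau^2$ give a force of relative size $O(\delta^{1/2})$, with the loss of one derivative.

The remaining terms involve the corrections $h_4-h_4^0$. A node of level $j$ is forced only where its sibling or both its parents are present. By \eqref{eq:beta}, for $\tau\geq1$ the nodes of level $j$ other than the roots are thus supported in $V\geq c\delta2^{-j}(\tau-1)-C\ell$. A catalyst ray crosses this region in time $O(\ell)$. In it, even if we include the times $1-w\ell_*\leq\tau\leq1$,
\[
 \tau\lessapprox\delta^{-3},\qquad\int\tau^2\,\dd\tau\lessapprox2^j\ell\delta^{-17}.
\]
Measure the correction of a catalyst in units of $\mathsf k=|g|\delta^{-7}\mathsf h^3\ell$. The correction generated by nodes of size $\mathsf h$ is then $\lessapprox\delta\mathsf k$. A correction of size $\mathsf k$ exerts on the nodes a force of relative size
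\begin{equation}\label{eq:tail}
 |g|\mathsf h\mathsf k\int\tau^2\,\dd\tau\lessapprox\delta^{1-7-17}\mathsf h^4\ell^2=\delta .
\end{equation}
Picard iteration around Step 1 therefore gains $\delta^{1/3}$ at each step. Finitely many steps give the required accuracy. For $|V|\leq9\ell$ and $\theta|Y|\leq\varrho_++d_n/6$, the roots emerge with amplitude $\mathsf r(1+O(\delta^{1/3}))e$. They move by only $\approx\delta^2\ell$ before the last trigger arrives.

For the linearized system, which is complex and vector valued, we use exact transport. Weight the nodes of level $j$ by $C_0^j\mathsf h$ and the catalysts by $C_0^j\mathsf k$. By Gr\"onwall's inequality, the passage of the model catalysts of one level multiplies the perturbations of the nodes concerned by a constant. If $C_0$ is larger than twice this constant, the system containing only these couplings has a bounded forward solution operator in the weighted norm. All other couplings join equal or adjacent levels and have norm $\lessapprox\delta$, by the preceding estimates. Derivatives of the coefficients are bounded in the same norm. Since $C_0^J\leq\lambda^C$, we obtain $B=\cO(\sigma)$.

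\emph{Step 3: production of the signals.} Fix $\zeta$ and its trigger $c_i$. Label the rays of $\zeta$ and $\zeta^*$ by the values of $(V,Y)$ at which they meet the central hyperplane of $c_i$. Identify equal labels, and replace the root by $\mathsf re$ and the trigger by its model. Up to a constant factor $\pm1+o(1)$, the equations \eqref{eq:env} become
\begin{equation}\label{eq:amp}
 \partial_\tau A_\zeta=q_iM\bar A_{\zeta^*}+F_1,\qquad\partial_\tau A_{\zeta^*}=q_iM^T\bar A_\zeta+F_2,\qquad M=M_\vartheta(e,e_*).
\end{equation}
We prescribe $A_\zeta$ in the future and $A_{\zeta^*}=0$ in the past. The singular value decomposition reduces \eqref{eq:amp} to real systems $x'=\mu qy+f_1$, $y'=\mu qx+f_2$, with $\mu\sim1$ by \eqref{eq:M}. The identity for $(x^2-y^2)'$ controls the two unknown boundary values. Integrating $x+y$ backward and $x-y$ forward then gives
\[
 \sup(|x|+|y|)\lesssim|x(+\infty)|+\|f_1\|_{L^1}+\|f_2\|_{L^1}.
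\]
Suppose the forces vanish for $\Theta_i\geq w\log^2\lambda$. There the solution is a multiple of $(\cosh,\sinh)(\mu\int_{-\infty}^\tau q)$. It has decreased by $e^{-c\log^2\lambda}$ where $\Theta_i=(w+1)\log^2\lambda$, and we cut it off at that point. The error is smaller than any power of $\lambda$. In this way a prescribed signal is produced from no incoming wave.

We prescribe the models of generation $n+1$ and treat all remaining terms by iteration. Roots and triggers are integrated forward. Measure signals and idlers in units of $\mathsf s_\zeta$, corrections of roots in units of $\delta^{1/4}\mathsf r$, and corrections of triggers in units of $\lambda^{-1/2}\mathsf c$. The interactions take place in the sets $\mathcal Z_i$. In each of them a ray of a root, signal or idler meets only one quartet.

In \eqref{eq:amp} the deviation of the root from $\mathsf re$, and that of $\tau$ from $\tau_*$, contribute $\lessapprox\delta^{1/4}$. The correction of the trigger contributes $\lessapprox\lambda^{-1/2}\delta^{-18}$. On the support of $q_i$ the two labels differ by $\lessapprox\tilde r^2\tau_*\ell\approx\ell^2\delta^2$ in $V$ and by $O(\delta)$ in $Y$. This shift contributes $\lessapprox\delta$, with the loss of one derivative $Z$. By \eqref{eq:budget}, the total change of a root is $\lessapprox\delta^2\mathsf r$. The change of a trigger is
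\[
 \lessapprox|g|\tau_*^2\mathsf r^3T\approx\delta^{-18}\mathsf r^2/\mathsf c\lessapprox\delta^{-76}\lambda^{-1}\mathsf c .
\]
The same bounds hold for differences and for derivatives. So each step gains $\delta^{1/5}$ and enlarges $w$ by a constant factor. The linearized system is solved by the same iteration, with zero final signals. It preserves real and imaginary parts because $A^0$ and $g$ are real.
\end{proof}

\section{Construction of an approximate solution}\label{sec:approx}

\subsection{The ansatz}

We look for $u=\exp_mW$. The non-oscillating part $m$ solves $\cT(m)=f$ exactly on $[-1,0)\times\R^3$, for a force $f$ to be chosen, and equals a small constant $m_0$ for $t\leq-5L_0$. In the coordinates of generation $n$, $W$ is \eqref{eq:lead} plus a finite real sum
\[
 a\tau\sum_{\xi,\ |j|\geq2}H_{j\xi}\,e^{ij\Lambda\ip\xi z}
 +a^{2.3}\tau\sum_{|\ip kk|\geq\lambda^{-C}}H_k\,e^{i\Lambda\ip kz}.
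\]
The coefficient of a word $k$ is supported where $k$ is a word of bounded length in the frequencies present. This property is preserved by products, so Lemma~\ref{lem:select} applies to all expressions below. Nonlinear functions of $W$ are replaced by Taylor polynomials, with negligible error. The number of products we form depends only on $\kappa$, which determines $S$ in Lemma~\ref{lem:generic}. Throughout,
\begin{equation}\label{eq:small}
 A-A^0,\ H,\ m=\cO(a^{0.6})\text{ on the tubes},\qquad|\partial Z^\alpha m|\leq C_\alpha|t|^{\nu-1},
\end{equation}
where $\nu=0.00072$. Note that $a^{0.75}\ll L^\nu\ll a^{0.7}$. By the $n$th \emph{slab} we mean $\mathcal C\cap\{L_+/8\leq|s|\leq8L\}$. It reaches back to $t=-1$.

\begin{lemma}\label{lem:transport}
Let $\nabla$ be a smooth connection on a vector bundle over a neighborhood of $p$. On the slab, the parallel transport of $u^*\nabla$ along the $v$-lines and its inverse are bounded. Up to a negligible error they are finite oscillatory sums as above, with coefficients $\cO(1)$.
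\end{lemma}
\begin{proof}
In the radial gauge the connection form is $\frac12F_p(u,\partial_Vu)+O(|u|^2)\partial_Vu$, with $F_p$ antisymmetric. Off the tubes it is integrable along the line by \eqref{eq:small}. On the tubes its non-oscillating part is $\cO(a^{0.6})$, because $F_p(\bar A,A)=0$ for real $A$. Its oscillating part is $\cO(a^{1.6}\Lambda)$. Since $|\omega(k)|\geq\lambda^{-C}$, a gauge transformation $1+\cO(a^{1.6})$ removes this part up to $\cO(a^{1.2})$. Repeating, we make the oscillating part negligible. The remaining equation has an integrable coefficient, as do its $Z$-derivatives.
\end{proof}

\subsection{The probes}\label{sec:probe}

Section~\ref{sec:exact} requires weak waves of very high frequency to be present already; we call them \emph{probes}. Let $B_*$ be a large absolute constant, with $\kappa_0\gg B_*$. Let $\varpi_n\sim L^{-B_*}$ be a power of two and put $\mathsf p_n=L^\kappa$. Let $(\mathbf E_l)$ be an orthonormal frame along $u$, parallel along the $v$-lines and constant near $t=-1$. Take $\chi_n(s)$ supported in the slab and equal to one for $L_+/4\leq|s|\leq4L$. We start from
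\begin{equation}\label{eq:probe}
 \mathcal P=\sum_n\mathsf p_n\chi_n(s)\sum_{l=1}^{\dim N}2\cos(l\varpi_ns)\,\mathbf E_l .
\end{equation}
Expand $\cF_u(\mathcal P)$ in the exponentials $e^{i\sigma s}$. On the $n$th slab $\sigma\in\varpi_{n-1}\Z$. Since
\begin{equation}\label{eq:fast}
 D^\alpha D_\alpha(e^{i\sigma s}B)=e^{i\sigma s}(-4i\sigma D_vB+D^\alpha D_\alpha B),
\end{equation}
terms with $\sigma\neq0$ are removed by integration in $v$. Derivatives of $u$ cost fixed powers of $L^{-1}$, so each round gains $\varpi^{-1/2}$. We make a number of rounds depending on $\kappa$, localized by cutoffs in $s$. This gives a field $\mathcal P[u]$ with
\[
 \cF_u(\mathcal P[u])=\cT(u)+\mathcal B(u)+\text{negligible}.
\]
The term $\mathcal B(u)$ is at least quadratic in the probes. It is obtained from $u$ and the frame by products, derivatives and $v$-integrals. By Lemmas~\ref{lem:select} and \ref{lem:transport} it is an oscillatory sum of our form. Its coefficients, and their Lipschitz constants with respect to $(A,H,m)$, are $\cO(\mathsf p^{3/2})$. Its non-oscillating coefficient may be nonzero on the whole slab.

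\subsection{The non-oscillating part}\label{sec:mean}

We shall have $f=\sum f_n$, with $f_n$ supported near $1/2\leq\tau\leq3\lambda/4$. We measure it in the coordinates of generation $n$, that is, after multiplication by $L^2\theta^2\tau^{-2}$. Say that a force has \emph{size} $\sigma$ if it is $\cO(\sigma)$ for $|t|\leq5L$ and $\cO(L^{B_*}\sigma)$ for $|t|\geq5L$.

If each $f_n$ has size $a_n^{0.78}$, then
\[
 \int_{-1}^t\|f\|_{\dot H^j}\,\dd t'\ll|t|^{\nu+1/2-j}\qquad(j=1,2).
\]
The energy estimates give the same bounds for $\|\partial m\|_{\dot H^j}$. Indeed, assume these bounds. Then $\|\partial m\|_\infty^2\lesssim\|\partial m\|_{\dot H^1}\|\partial m\|_{\dot H^2}$ gives $|\partial m|\leq|t|^{\nu-1}$, and with $\dot H^1\subset L^6$ the nonlinearity is $O(|t|^{2\nu-1/2-j})$ in $\dot H^j$. So the bootstrap closes. The fields $Z$ are symmetries of the equation. Hence $Z^\alpha m$ solves the linearized equation with sources of lower order, and the same argument gives the second bound in \eqref{eq:small}.

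Let $m_{(n)}$ be the solution with force $f_0+\dots+f_n$; it is smooth up to $t=0$. A change of $f_n$ of size $\sigma$ changes $m_{(n)}$ by $\cO(\sigma)$. This follows from the energy estimate for the difference, with a lower order term weighted by $(|t|+L_+)^{-1}$. That estimate loses $\lambda^C$ for forces in $|t|\leq5L$ and a fixed power of $L^{-1}$ for earlier ones. By finite propagation, $f_n$ does not affect $m$ at values of $\tau$ below its support.

\subsection{The iteration}

\begin{proposition}\label{prop:approx}
There is a smooth map $u$ on $[-1,0)\times\R^3$, of the above form and satisfying \eqref{eq:small}, with the following property. On the $n$th slab, $n\geq1$, the derivatives of $\cF_u(\mathcal P[u])$ of order at most $\kappa$ are $O(L^{10\kappa^2})$.
\end{proposition}
\begin{proof}
We treat the generations in order. Assume that $\cT(u)+\mathcal B(u)$ is negligible for $\tau\leq0.6$. Assume that for $\tau\geq1/4$ only the supply packets of generation $n$ are present. Assume that there $f$ and the deviation of $A$ from the models are at most $a^{0.8}$, and $H$ is at most $a^{0.6}$, with all $Z$-derivatives and with universal constants $C_\alpha$. Finally assume for the moment that
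\begin{equation}\label{eq:vertex}
 |m_{(n-1)}(0,0)|\leq2a^{0.7}.
\end{equation}
Then $m=\cO(a^{0.7})$ on the tubes. For $n=0$ we switch the models on by a cutoff in $1/5\leq\tau\leq1/4$ and ignore the error for $\tau\leq0.6$.

\emph{The residual.} Replace the models by $A^0$. Expand \eqref{eq:F} around $m$ and add $\mathcal B$, pulled back in the same way. Normalize the coefficients of the resonant words by $a\Lambda$ and those of the other nonzero words by $a^{2.3}\Lambda^2\ip kk$. Up to harmless factors the coefficients of the residual are
\begin{equation}\label{eq:res}
\begin{aligned}
 &\mathcal E'(A^0)(A-A^0)+\mathcal Y_1(\Im A)+\mathcal Y_2(m)+\mathcal N_\xi,&\qquad&X_\xi H_{j\xi}+\mathcal N_{j\xi},\\
 &f+\mathcal Y_3(\Im A)+\mathcal N_0,&&H_k+\mathcal N_k .
\end{aligned}
\end{equation}
Here the $\mathcal Y_i$ are pointwise linear maps with real values and coefficients $\cO(1)$. Under \eqref{eq:small}, $\mathcal N_k=\cO(a^{0.7})$ and the other remainders are $\cO(a^{0.9})$. All remainders have Lipschitz constant $\cO(a^{0.3})$, with a loss of finitely many derivatives.

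To verify this, note that $a^2\Lambda=1$ and that $D-\partial$ is quadratic in $m$. In the resonant equations the only nonlinear terms of order one are cubic, with both derivatives on phases. Those in which all three frequencies are parallel vanish. By Lemma~\ref{lem:select} the others are quartets and trivial resonances, with the curvature evaluated at $m$. Linearizing them gives $\mathcal E'$, the term $\mathcal Y_1$ from \eqref{eq:xpm}, and the term $\mathcal Y_2$. The last is real, and is supported where quartets interact, because \eqref{eq:env} is real and \eqref{eq:xpm} vanishes for real amplitudes and any curvature tensor. No term of this order is linear in $H_{j\xi}$.

In the non-oscillating equation, three resonant words add up to zero only if they are parallel. So the cubic terms contribute $\cO(a)+\cO(a^{0.3}H_k)$. The term with $\Phi_2$ contributes $\partial m$ times a quadratic form in the amplitudes. That form vanishes for real $A$, since the terms from $\xi$ and $-\xi$ cancel. It remains to consider the quartic term, which is of order one. It too vanishes for real $A$, whatever $m$ is. Indeed the contributions of $(\xi,-\xi,\eta,-\eta)$ change sign when $\xi$ and $-\xi$ are exchanged, while those of a quartet are purely imaginary and cancel against their conjugates. Its linearization is therefore of the form $\mathcal Y_3(\Im A)$. All other terms are $\cO(a)$. This proves \eqref{eq:res}.

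\emph{The correction.} The linear part of \eqref{eq:res} is triangular. Given a residual of size $\sigma$, correct $H$ by forward integration or by subtraction, and $\Im A$ by Proposition~\ref{prop:env}. Then correct $f$ and recompute $m$. Finally correct $\Re A$ by Proposition~\ref{prop:env}. The corrections are $\cO(\sigma)$, and the new residual is $\cO(a^{0.3}\sigma)$ plus a negligible term. At the start we discard the residual below $\tau=1/2$ by a cutoff in $1/2\leq\tau\leq0.6$. At each step we also cut the residual off within $0.6\lambda\leq\tau\leq0.75\lambda$, using a cutoff supported where the previous one equals one. After a number of steps depending on $\kappa$, the residual is negligible for $\tau\leq0.6\lambda$.

In the first step, the residuals that determine $\Im A$ and $f$ are $\cO(a^{0.8})$ and the others are $\cO(a^{0.6})$. All later corrections are $\cO(a^{0.9})$. So \eqref{eq:small} holds and $f_n$ has size $a^{0.8}$. For $\tau\geq\lambda/4$ no quartet interacts, and the initial residual consists of the remainders alone. The same is true of the residual of the harmonics of the signals on their whole tubes. Since $A$ is integrated backward for $\tau\geq\lambda/4$, we obtain there $A-A^0,f=\cO(a^{0.9})$ and $H=\cO(a^{0.7})$. These bounds improve on the hypotheses for generation $n+1$.

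It remains to make the constants $C_\alpha$ universal again. We average the corrections over the group generated by $Z_+$, against a fixed Schwartz kernel of integral one with vanishing moments, truncated at radius $\lambda^{\epsilon/100}$. Because $Z_+$ is smaller than $Z$ by $\lambda^{-\epsilon/30}$, the change is negligible, and the supports are preserved up to harmless enlargements. All $Z_+$-derivatives of the averages are bounded by universal multiples of the supremum norms. Thus each generation uses only finitely many derivatives, and the induction closes.

\emph{The value at the vertex.} We now arrange \eqref{eq:vertex}. The construction depends continuously on $m_0$. Multiply $f_n$ by a continuous function of $|m_{(n-1)}(0,0)|/a^{0.7}$ which is one on $[0,1]$ and zero on $[2,\infty)$. The force $f_n$ changes the value at the vertex by at most $a^{0.75}$. So if the ratio ever exceeds one, all later ratios exceed two, all later forces vanish, and the limiting value is nonzero. The limiting value is a continuous function of $m_0$, uniformly close to the identity on a small fixed ball. By Brouwer's theorem it has a zero. For this $m_0$ no force is modified and \eqref{eq:vertex} always holds.
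\end{proof}

All tubes lie in $x_1\geq|t|/2$, since there $\theta|Y|\leq1/2$ and $\theta^2\tau|V|\ll1$. We record that
\begin{equation}\label{eq:ubounds}
 |u|\lesssim|t|^\nu\text{ on }\mathcal C,\qquad|\partial^ku|\leq C_k|t|^{-2k},\qquad
 |\partial u|\leq|t|^{-1}\text{ for }x_1\leq|t|/4 .
\end{equation}
For the second bound, note that the parts of $f_n$ at earlier times are smaller than $\mathsf p_n$, and $\kappa_n\to\infty$.

\section{Removal of the error and construction of blowup}\label{sec:exact}

\subsection{Producing a force by free waves}

For each generation put
\[
 \mu=\mathsf p^{-2},\qquad\gamma=\mu^{-\kappa},\qquad\varepsilon=\gamma^2\mu\mathsf p=L^{4\kappa^2-\kappa}.
\]
These numbers change by less than a factor $L^{-1}$ from one generation to the next. In this section we use Cartesian coordinates and the Minkowski inner product.

\begin{lemma}\label{lem:control}
Fix $B_0$, and let $B_*$ be large in terms of $B_0$. Let $G_n$ be vector fields along $u$, supported in $L_+/3\leq|s|\leq3L$, with $|\partial^kG_n|\leq C_k\varepsilon L^{-B_0(k+1)}$. There is a smooth field $\mathcal Q$ along $u$ on $\mathcal C$ such that, on the $n$th slab,
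\begin{equation}\label{eq:control}
 \Bigl\|\cF_u(\mathcal P+\mathcal Q)+\sum_jG_j\Bigr\|_{C^3}\leq\varepsilon L^{B_0}.
\end{equation}
For $k\leq6$, and for each fixed $k$ once $n$ is large, the $C^k$ norms of $\mathcal Q$ and of this error are at most $L^{\kappa^2}$. The same estimates hold for differences, multiplied by the normalized size of the difference of the $G_j$.
\end{lemma}
\begin{proof}
We write $L^{-O(1)}$ for powers that depend on $B_0$ but not on $B_*$ or $\kappa$.

\emph{The waves.} For each $n$, each triple of frame indices $(l_1,l_2,l_3)$ and each integer $1\leq j\leq L^{-O(1)}$, take the null covectors
\[
 \eta=\mu\,\dd s+\mathbf k\cdot\dd y+\frac{|\mathbf k|^2}{4\mu}\dd v,\qquad
 \eta'=\eta+l_3\varpi\,\dd s-j\,\dd v,\qquad|\mathbf k|^2=\frac{4j\mu(\mu+l_3\varpi)}{l_3\varpi}.
\]
Their rays make an angle at most $\varpi^{-1/2}L^{-O(1)}$ with the $v$-lines. Choose the directions of the vectors $\mathbf k$ so that covectors of different pairs, from equal or adjacent generations, have inner product at least $\mu^2\varpi^{-3}$ in modulus. At $t=-1$ give $\eta$ the amplitude $\chi_n\mathbf E_{l_2}$ and $\eta'$ the amplitude $\phi_{j,l}(s,y)\mathbf E_{l_1}$. The scalars $\phi_{j,l}$ are chosen below. Linear geometric optics gives a real sum $\mathcal Q_1$ of these waves with $\cF_u'(\mathcal P)\mathcal Q_1$ negligible, since derivatives of the coefficients cost only powers of $\varpi$.

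Put $\mathcal Q=\gamma\mathcal Q_1+\gamma^2\mathcal Q_2$, with the factors $\gamma$ of the generations involved. Terms cubic in $\gamma$ are much smaller than $\varepsilon L^{B_0}$. We choose $\mathcal Q_2$ to remove the oscillating quadratic terms. Products of waves from different pairs are removed, to any order, by dividing by the symbol of $\Box$. Products with phase $2\eta$, $2\eta'$ or $\eta+\eta'$ are removed, to any order, by transport along $\eta$. The remaining products have phase $0$ or $\pm(\eta'-\eta)$. Expand them to first order in the probes, with error $O(\mathsf p^{3/2}\mu)$. All resulting terms with a factor $e^{i\sigma s}$, $\sigma\neq0$, are removed by \eqref{eq:fast}, up to $\mu\mathsf p\varpi^{-10}$.

\emph{The non-oscillating terms.} Those containing no probe come from a wave and its own conjugate. Their part of order $\mu$ cancels, because the leading amplitude is a scalar times a real vector. They are therefore $O(\varpi^{C})$, while $\mu\mathsf p=\mathsf p^{-1}$.

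Those containing one probe come from $\eta'$, $-\eta$ and $-l_3\varpi\,\dd s$, and carry the factor $e^{-ijv}$. Define the real section
\[
 \phi=2\Re\sum_{j,l}i\,\phi_{j,l}\,e^{-ijv}\,\mathbf E_{l_1}\otimes\mathbf E_{l_2}\otimes\mathbf E_{l_3}.
\]
By \eqref{eq:F}, there are three contributions of order $\mu\mathsf p$.

The first comes from the cubic term of $\Phi_3$. The inner product of $\eta'$ with $\eta$ is $O(\varpi j)$, and that of $\eta'$ with $-l_3\varpi\,\dd s$ is $2\mu j$. So \eqref{eq:tri} gives the term $4\mu\mathsf p\,R(D_v\phi)$, where $R(X\otimes Y\otimes Z)=R(X,Y)Z$.

The second comes from the quadratic part of $\Phi_2$, with the derivative on $\eta$ or $\eta'$. It is $\mu\mathsf p$ times a real tensor applied to $\partial_vu$ and $\phi$.

The third comes from applying the linear part of $\Phi_2$ twice. Two of the three waves force a wave at the frequency opposite to the third. Its transport equation has real coefficients, since the factors $i$ on its two sides cancel. It is solved by a $v$-integral of a tensor applied to $\partial_vu$ and the two amplitudes, with the phase $e^{-ijv}$. The interaction with the third wave supplies one more factor $i\partial_vu$. If the forced wave has the frequency of the probe, its size is $\mu/(l_3\varpi)$ and the derivative on the probe restores $l_3\varpi$.

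Replacing the rays by $v$-lines and dropping all other terms costs $\mu\mathsf p\varpi^{-1/2}L^{-O(1)}$. The resulting force is therefore $\varepsilon$ times
\begin{equation}\label{eq:force}
 4R(D_v\phi)+\mathcal A_1(\partial_vu,\phi)+\mathcal A_2(\partial_vu,\phi'),\qquad D_v\phi'=\mathcal A_3(\partial_vu,\phi).
\end{equation}
Here the $\mathcal A_i$ are fixed smooth real tensors on $N$, and $\phi'$ collects the three integrals and vanishes at $t=-1$.

\emph{The choice of amplitudes.} By \eqref{eq:M}, $R:TN^{\otimes3}\to TN$ is onto near $p$. Let $R^\dagger$ be a smooth right inverse. Then \eqref{eq:force} equals $-G_n/\varepsilon$ if
\[
 4D_v\phi=-R^\dagger\bigl(G_n/\varepsilon+\mathcal A_1(\partial_vu,\phi)+\mathcal A_2(\partial_vu,\phi')\bigr).
\]
Together with the equation for $\phi'$, this is an inhomogeneous parallel transport equation for a smooth connection over $N$. By Lemma~\ref{lem:transport}, its solution with zero initial data is $L^{-O(1)}$, and each derivative costs $L^{-O(1)}$. Extend $\phi$ beyond the cone to a $2\pi$-periodic function of $v$ with mean zero, and let its Fourier coefficients define $\phi_{j,l}$. Truncating at a suitable $j=L^{-O(1)}$ costs less than $L^{B_0+2}$ in \eqref{eq:force}. For large $B_*$ we obtain \eqref{eq:control}.

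The higher norms are bounded by $\gamma\mu^{k+C}$. The field $\mathcal Q$ is a polynomial of degree two in the $G_j$, so the estimates apply equally to differences.
\end{proof}

\subsection{A stabilized linear estimate}

Let $\mathcal L=\cF_u'(0)=D^\alpha D_\alpha+R(\cdot,\partial^\alpha u)\partial_\alpha u$. Put $\mathfrak m=|t|^{-4}\chi(x_1/|t|)$, where $\chi$ is smooth and nondecreasing, zero below $1/8$ and one above $1/4$.

\begin{lemma}\label{lem:energy}
Let $F$ be supported in $|x|\leq2|t|$ and vanish to infinite order in $H^k$ as $t\uparrow0$. Then $\mathcal L\Psi-\mathfrak m^2\Psi=F$ has a solution with
\[
 \|(\Psi,\partial\Psi)(t)\|_{H^k}\leq C_k\int_t^0|t'|^{-C_k}\|F(t')\|_{H^k}\,\dd t' .
\]
\end{lemma}
\begin{proof}
Use the energy $\mathcal H^2=\int|D\Psi|^2+(\mathfrak m^2+t^{-2})|\Psi|^2\,\dd x$. The curvature terms in its derivative are bounded by $C|\partial u|^2|\Psi||D\Psi|$. By \eqref{eq:ubounds}, $|\partial u|^2\lesssim|t|^{-1}(\mathfrak m+|t|^{-1})$. Moreover $\partial_t\mathfrak m\geq0$. Hence $-\mathcal H'\leq C\mathcal H/|t|+\|F\|_{L^2}$, which gives the case $k=0$. Commuting with covariant derivatives produces terms controlled by the lower energies, with coefficients polynomial in $1/|t|$. The solution is the limit of those with zero data at times tending to zero.
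\end{proof}

\subsection{The exact solution and the singularity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work for $t\geq-L_2$ and look for $U=\exp_u(\mathcal P+\mathcal Q+\Psi)$. Put $\varepsilon(t)=\varepsilon_n$ for $L_{n+1}<|t|\leq L_n$. Consider the ball of all $F$ supported in $|x|\leq2|t|$ with $\|F(t)\|_{H^3}\leq\varepsilon(t)$, extended by zero to earlier times. Lemma~\ref{lem:energy} gives $\Psi$ with $\|(\Psi,\partial\Psi)\|_{H^3}\leq|t|^{-C}\varepsilon(t)$, for an absolute constant $C$.

On the support of $\mathfrak m$ near the cone we have $|s|\sim|t|$. Decompose $\mathfrak m^2\Psi$ there by a partition of unity in $s$, and let $G_n$ be the $n$th piece mollified in space and time at scale $L_n^{B_1}$. For a large absolute constant $B_1$,
\[
 \Bigl\|\mathfrak m^2\Psi-\sum G_n\Bigr\|_{H^3(|x|\leq|t|)}\leq|t|^{10}\varepsilon(t).
\]
The $G_n$ satisfy the hypothesis of Lemma~\ref{lem:control} for an absolute constant $B_0\geq20$. This fixes $B_*$. Let $\mathcal Q$ be the resulting field. On the cone,
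\begin{equation}\label{eq:fix}
 \cF_u(\mathcal P+\mathcal Q+\Psi)=F+\Bigl[\cF_u(\mathcal P+\mathcal Q)+\sum G_n\Bigr]+\Bigl[\mathfrak m^2\Psi-\sum G_n\Bigr]+\mathcal N .
\end{equation}
By \eqref{eq:F}, $\mathcal N$ contains at most one derivative of $\Psi$. Each of its terms has one factor $\Psi$ and a further factor $\mathcal P$, $\mathcal Q$ or $\Psi$, possibly differentiated. So the last three terms of \eqref{eq:fix} are $O(|t|^{10}\varepsilon(t))$ in $H^3$, and the same holds for differences. Extending them to $|x|\leq2|t|$ costs at most $|t|^{-3}$. Setting $F$ equal to minus this extension therefore defines a contraction. Its fixed point gives a wave map $U$ on the cone.

The iterates vanish to infinite order at $t=0$ in every $H^k$, uniformly, by induction on $k$. The first bracket in \eqref{eq:fix} does so by Lemma~\ref{lem:control}. The second is controlled in $H^k$ by the norm of $F$ in $H^{k-1}$. The top order part of $\mathcal N$ has a coefficient that vanishes to infinite order, and it is handled by Lemma~\ref{lem:energy} and Gr\"onwall's inequality. The series defining $\mathcal P$ and $\mathcal Q$ converge in every $C^k$, since $\kappa_n\to\infty$. Time derivatives follow from the equation. Thus $U$ is smooth on the closed cone away from the vertex, and $U-u$ vanishes to infinite order at the vertex.

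By \eqref{eq:ubounds}, $|U|\lesssim|t|^\nu$ and $|\partial U|\lesssim|t|^{-2}$. Hence $U$ is H\"older continuous up to the vertex, and it takes values in $\mathcal U$ if $L_0$ is small. Near $(\tau,V,Y)=(\tau_*/2,-\ell,0)$ only the two roots are present, with amplitudes comparable to $\mathsf r$. At some point there,
\[
 |t||\partial U|\geq\lambda^{-C}a\Lambda\geq\Lambda^{1/4}.
\]
This proves \eqref{eq:rate}. After rescaling, the cone is $\mathcal C$.

Extend the data at $t=-1$ smoothly from the closed unit ball, and cut them off in normal coordinates. For $d>3$, first extend them as constant in the additional variables. By finite propagation and uniqueness, the solution agrees with $U$ in the backward cone as long as it is smooth. By \eqref{eq:rate} its lifespan is at most one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A plane that extremizes the sectional curvature at $p$ satisfies the first condition in \eqref{eq:H}, by the first variation. If all sectional curvatures at $p$ have the same strict sign, then $R(\cdot,e)e$ is definite on $e^\perp$. This gives (1) and the first part of (2). For a complete flat target, the equation lifts to the linear wave equation on the universal cover.

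The algebraic curvature tensors satisfying \eqref{eq:H} form a semialgebraic set. It is dense, because adding a small tensor of constant curvature preserves the invariant plane and shifts the spectrum of $R(\cdot,e)e$. It therefore contains an open dense set. The metrics whose curvature at a given point lies in that set give (3).
\end{proof}

\section{Concluding remarks}

In two space dimensions global regularity depends on the global geometry of the target. Theorem~\ref{thm:main} shows that from dimension three on, the curvature at one point is enough to destroy it. It also shows that small oscillation and H\"older continuity do not imply regularity at the vertex of a cone.

The theorem passes to any manifold containing a totally geodesic submanifold that satisfies \eqref{eq:H}. We have not treated all non-flat targets of dimension three or more: the invertibility \eqref{eq:M} is used both to prescribe the signals and to solve \eqref{eq:force}. We make no claim of stability, and we do not exclude an earlier singularity outside the cone for the extended data.

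\begin{thebibliography}{99}
\bibitem{CST} T. Cazenave, J. Shatah and A. S. Tahvildar-Zadeh, \emph{Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 68 (1998), 315--349.
\bibitem{Colbrook} M. J. Colbrook, \emph{Harmonic spheres and singularities of critical wave maps}, arXiv:2612.25611.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,1/2-\epsilon}\cap L^2$ force}, preprint, 2023.
\bibitem{Coron} J.-M. Coron, \emph{Control and Nonlinearity}, American Mathematical Society, 2007.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013), 377--407.
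\bibitem{DG} R. Donninger and I. Glogi\'c, \emph{On the existence and stability of blowup for wave maps into a negatively curved target}, Anal. PDE 12 (2019), 389--416.
\bibitem{DM} R. Donninger and F. Moscatelli, \emph{Blowup stability of wave maps without symmetry}, arXiv:2601.19516.
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 51--113.
\bibitem{NY} T. Nishitani and K. Yagdjian, \emph{Parametric resonance in wave maps}, arXiv:1104.2883.
\bibitem{Shatah} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988), 459--469.
\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010), 231--264.
\bibitem{Tao} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016), 601--674.
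\bibitem{Tataru} D. Tataru, \emph{The wave maps equation}, Bull. Amer. Math. Soc. 41 (2004), 185--204.
\bibitem{Wei} X. Wei, \emph{Finite-time blowup for six-dimensional wave maps into a negatively curved target}, arXiv:2611.35933.
\bibitem{Zheng} F. Zheng, \emph{Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509.
\end{thebibliography}
\end{document}
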